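\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand\R{\mathbb{R}}
\newcommand\ee{\mathbf{e}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cI{\mathcal{I}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\cY{\mathcal{Y}}
\newcommand\ud{\,\mathrm{d}}

\title[Infinitely many internal modes]{Radiation damping of infinitely many internal modes for radial Klein--Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

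\begin{document}

\begin{abstract}
We study radial nonlinear Klein--Gordon equations whose potential has a slowly decaying attractive tail, so that the linear flow may have infinitely many bound states. When their frequencies exceed half the mass and a Fermi golden rule holds for each of them and at the threshold, we prove asymptotic stability in the energy space. We verify these conditions by hand for the 't Hooft--Polyakov monopole with infinite Higgs mass. We also verify them for the cubic equation with a Coulomb potential, for all charges in an explicit interval outside a countable set.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Consider the following equation for a real function $u$ vanishing at $r=0$:
\begin{equation}\label{eq:u}
u_{tt}+Lu=N(u),\quad (t,r)\in\R\times(0,\infty),
\end{equation}
where
\[
L=-\partial_r^2+1+V(r),\qquad N(u)=\frac{a(r)u^2+bu^3}{r^2}.
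\]
Here $b\in\R$, and $V$, $a$ are smooth real functions on $(0,\infty)$. At the origin, we suppose that for $\ell=0$ or $\ell=1$,
\begin{equation}\label{on:0}
V=2\ell r^{-2}+O(r^{-1}),\qquad a=O(r^{1-\ell}).
\end{equation}
When $\ell=0$, \eqref{eq:u} is a Klein--Gordon equation on $\R^3$ for the radial function $u/r$. The case $\ell=1$ arises in Yang--Mills theory. For large $r$, we suppose that there are $\alpha,c_0>0$ such that, for all $j,n\geq0$,
\begin{equation}\label{on:infty}
V^{(j)}=O(r^{-\alpha-j}),\qquad V'\geq c_0r^{-3},\qquad a^{(j)}=O(r^{-n}).
\end{equation}
The model tails are $V=-\gamma r^{-\alpha}$ with $\gamma>0$ and $0<\alpha\leq2$. The conserved energy is
\begin{equation}\label{def:e}
\int_0^\infty e\ud r,\qquad e=\frac12\left(u_t^2+u_r^2+(1+V)u^2\right)-F,\qquad F=\frac{au^3}{3r^2}+\frac{bu^4}{4r^2},
\end{equation}
and the energy space is $H^1_0\times L^2$ on $(0,\infty)$.

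The operator $L$, with form domain $H_0^1$, has essential spectrum $[1,\infty)$. Each eigenvalue $\omega^2\in(0,1)$ is an \emph{internal mode} and gives a time periodic solution of the linear equation. If $\limsup_{r\to\infty}r^2V<-\frac14$, there are \emph{infinitely many} eigenvalues. They accumulate at $1$, and their eigenfunctions spread to arbitrarily large distances. The question addressed here is whether the nonlinearity damps all of them. Set
\[
\Sigma=\{\omega\in(0,1):\omega^2\mbox{ is an eigenvalue of }L\}\cup\{1\}.
\]

\begin{hypothesis}[Position of the internal modes]
The spectrum of $L$ lies in $(\frac14,\infty)$.
\end{hypothesis}

The energy is then coercive near $0$. If $\delta=\|(u,u_t)(0)\|_{H^1\times L^2}$ is small, the solution is global (see Lemma~\ref{LE:1}) and
\begin{equation}\label{eq:stab}
\sup_{t\in\R}\|(u,u_t)(t)\|_{H^1\times L^2}\leq C\delta.
\end{equation}

Let $a_pu^p$ be the leading term of $N$. That is, $p=2$ and $a_2=a/r^2$ if $a\not\equiv0$, while $p=3$ and $a_3=b/r^2$ if $a\equiv0$. For $\tau>0$, let $Y_\tau$ be the solution of
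\[
LY_\tau=\tau^2Y_\tau,\qquad Y_\tau\sim r^{1+\ell}\mbox{ as }r\to0.
\]
It depends smoothly on $\tau$ and is bounded when $\tau>1$. Fix a smooth even function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $\chi_A(r)=\chi(r/A)$.

\begin{hypothesis}[Fermi golden rule]
For every $\omega\in\Sigma$,
\[
\liminf_{A\to\infty}|\Gamma_A(\omega)|>0,\quad\mbox{where}\quad
\Gamma_A(\omega)=\int_0^\infty a_pY_\omega^p\,Y_{p\omega}\,\chi_A\ud r.
\]
\end{hypothesis}

If $a_pY_\omega^pY_{p\omega}$ is integrable, as it is for $\omega<1$, this says that its integral is not zero.

\begin{theorem}\label{TH:1}
Suppose that \eqref{on:0}, \eqref{on:infty} and Hypotheses~1 and~2 hold. There are $\delta_0,C>0$ such that every solution of \eqref{eq:u} with initial data of norm $\delta\leq\delta_0$ in $H_0^1\times L^2$ satisfies
\begin{equation}\label{eq:main}
\int_\R\left(\int_0^\infty\frac{u_t^2+u_r^2+u^2}{(1+r)^6}\ud r\right)^p\ud t\leq C\delta^2.
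\end{equation}
Moreover, for every $R>0$,
\[
\lim_{t\to\pm\infty}\|(u,u_t)(t)\|_{H^1(0,R)\times L^2(0,R)}=0.
\]
\end{theorem}

\begin{remark}
Hypothesis~2 involves one frequency at a time. We require no lower bound uniform in $\omega$, no condition on the coupling of different modes, and no nonresonance condition between the frequencies. For $p=2$ and fixed $V$, it asks that $a$ avoid countably many hyperplanes.
\end{remark}

\subsection{References}
The nonlinear Fermi golden rule goes back to Sigal \cite{Si} and Buslaev--Perelman \cite{BP}. For the cubic Klein--Gordon equation on $\R^3$ with a short range potential, Soffer and Weinstein \cite{SW} proved the damping of a single bound state. Bambusi and Cuccagna \cite{BC} treated any finite number of bound states in the energy space, and Lei, Liu and Yang \cite{LLY} studied the rates of energy transfer. Quadratic nonlinearities were considered by L\'eger and Pusateri \cite{LP}.

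For kinks with internal modes, we refer to Kowalczyk--Martel--Mu\~noz \cite{KMM}, Kowalczyk--Martel \cite{KM} and Cuccagna--Maeda \cite{CM}, and to the recent articles \cite{CDKP,CLY}. The self-dual abelian Higgs vortex, which has one gap eigenvalue in the equivariant class, was treated in \cite{LPPSS}.

All these results concern a finite discrete spectrum, and their proofs use an ordinary differential system for the mode amplitudes. Slowly decaying attractive tails are nevertheless common in field theory. They occur for monopoles \cite{BT,FV,RS} and for relativistic Ginzburg--Landau vortices, whose linear theory is developed in \cite{PP}. To our knowledge, Theorem~\ref{TH:1} is the first asymptotic stability result in the presence of infinitely many internal modes.

\subsection{Applications}

\begin{example}[The Coulomb potential]
Let $Z>0$ and $b=\pm1$, and consider
\begin{equation}\label{eq:coulomb}
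\phi_{tt}-\Delta\phi+\phi-\frac{2Z}{|x|}\phi=b\phi^3,\qquad x\in\R^3.
\end{equation}
This is the equation of \cite{SW} with the potential of the hydrogen atom. Its radial eigenvalues are $1-Z^2/n^2$, $n\geq1$.
\end{example}

\begin{corollary}\label{CO:1}
There is an at most countable set $\mathcal Z\subset(0,\frac{\sqrt3}2)$, bounded away from $0$, with the following property. If $Z\in(0,\frac{\sqrt3}2)\setminus\mathcal Z$, then every real radial solution of \eqref{eq:coulomb} with sufficiently small data in $H^1\times L^2$ tends to $0$ as $t\to\pm\infty$, locally in the energy norm and in $L^q(\R^3)$ for $2<q\leq6$.
\end{corollary}

\begin{example}[The monopole with infinite Higgs mass]
In the $SU(2)$ Yang--Mills--Higgs theory of 't Hooft and Polyakov \cite{tH,Po}, an infinite Higgs mass constrains the Higgs field to have length one. In the hedgehog ansatz (see \cite[(2)--(3)]{FV}), the field equations then reduce to
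\begin{equation}\label{eq:mono}
w_{tt}-w_{rr}+w+\frac{w(w^2-1)}{r^2}=0,\qquad w(t,0)=1.
\end{equation}
The monopole is the positive static solution $W$ with $W(\infty)=0$; see \cite{KZ} and Sect.~\ref{S:7}. The perturbation $u=w-W$ solves \eqref{eq:u} with
\[
V=\frac{3W^2-1}{r^2},\qquad a=-3W,\qquad b=-1.
\]
Since $r^2V\to-1$, there are infinitely many internal modes.
\end{example}

\begin{corollary}\label{CO:2}
If $(w-W,w_t)(0)$ is sufficiently small in $H_0^1\times L^2$, then the solution of \eqref{eq:mono} is global and, for every $R>0$,
\[
\lim_{t\to\pm\infty}\|(w-W,w_t)(t)\|_{H^1(0,R)\times L^2(0,R)}=0.
\]
\end{corollary}

We do not know whether $\mathcal Z$ is empty, and we make no claim about scattering or nonradial data. Vortices and monopoles with finite Higgs mass have slowly decaying quadratic terms and are not covered by Theorem~\ref{TH:1}.

\subsection{Outline of proof}
We take two ideas from Kowalczyk and Martel \cite{KM}. The first is to control large scales by a local norm, through a virial identity that uses no spectral information. The second, and main one, is to obtain the golden rule by pairing the equation with a bounded generalized eigenfunction cut off at a scale $A$. This costs only $A^{-1/2}$ times the quantities being estimated.

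In \cite{KM}, the internal mode is subtracted from the solution at the outset. Here the projection on the discrete spectrum is not localized, and we never use it. Consequently, the local norms of $u$ can only be expected in $L^{2p}_t$, whereas a virial identity naturally gives $L^2_t$ bounds.

In Sect.~\ref{S:2}, we read the virial identity as a convexity inequality in time for weighted energies. Since the tail of $V$ is attractive, the maximum principle then gives $L^{2p}_t$ bounds at all scales, with a polynomial loss. In Sect.~\ref{S:3}, we show that this loss does not affect the radiation, because a source which varies slowly in $r$ does not radiate. In Sect.~\ref{S:4}, we perform the pairing of \cite{KM} at all frequencies simultaneously.

In Sect.~\ref{S:5}, we argue by contradiction. If \eqref{eq:main} fails, suitably normalized time translates converge to a nonzero linear solution, whose lowest frequency violates Hypothesis~2. The reduction to a linear rigidity statement is in the spirit of Martel--Merle \cite{MM}. The use of an extreme point of the time spectrum is reminiscent of Komech--Komech \cite{KK}. The corollaries are proved in Sects.~\ref{S:6} and~\ref{S:7}.

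\subsection*{Notation}
Constants $C$, and those implicit in $\lesssim$, do not depend on the solution or on the parameters $T$, $R$, $A$ below, unless indicated. We set
\[
\rho(r)=1+\max(r,0),\qquad \ee=u_t^2+u_r^2+u^2,\qquad E_R(t)=\int_0^R\ee\ud r.
\]
Fix $R_0\geq4$ such that $-\frac12\leq V<0$ and $V'\geq c_0r^{-3}$ on $[R_0,\infty)$. For $T\geq2$ and $t\in[0,T]$, let
\[
z(t)^2=E_{R_0+1}(t),\qquad \zeta(t)^2=\int_0^\infty\rho^{-6}\ee\ud r,\qquad
\cM=\delta+\|z\|_{L^{2p}(0,T)}^p.
\]
The functions $z$ and $\zeta$ are extended by $0$ outside $[0,T]$. Our goal is the bound $\cM\lesssim\delta$. For functions of $(t,r)$, we write $\|f\|_{q,s}=\|\rho^sf\|_{L^q_tL^2_r}$. We often use the inequalities $|u|\leq\sqrt r\,\|u_r\|_{L^2(0,r)}$ and $\|u/r\|_{L^2(0,R)}\leq2\|u_r\|_{L^2(0,R)}$.

\subsubsection*{The Cauchy problem}
By a solution we mean one which is continuous in $H^1_0\times L^2$ and satisfies $\ell r^{-3/2}u\in L^2_{\rm loc}(\R,L^2)$. Let $\widetilde N=(|a|u^2+|b||u|^3)/r^2$.

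\begin{lemma}\label{LE:1}
For $\delta$ small, there is a unique global solution, and it satisfies \eqref{eq:stab}. For all $t\in\R$ and $0<R\leq\infty$,
\[
\sup_{|s-t|\leq1}E_R(s)\lesssim E_{R+2}(t),\qquad
\int_{t-1}^{t+1}\int_0^R\widetilde N^2\lesssim E_{R+2}(t)^p.
\]
\end{lemma}

\begin{proof}
The equation $u_{tt}-u_{rr}+2\ell r^{-2}u+u=f$ is the radial Klein--Gordon equation in dimension $3+2\ell$ for $u/r^{1+\ell}$. The energy inequality and the Morawetz inequality \cite{Mo} (multiply by $u_r$) give
\[
\|(u,u_t)\|_{L^\infty(H^1\times L^2)}+\ell\|r^{-3/2}u\|_{L^2L^2}\lesssim\|(u,u_t)(0)\|_{H^1\times L^2}+\|f\|_{L^1L^2}.
\]
Multiplication by $V-2\ell r^{-2}$ maps $H_0^1$ to $L^2$. Moreover,
\[
\|\widetilde N\|_{L^2}\lesssim\|u\|_{H^1}^{p-1}\left(\|u\|_{H^1}+\ell\|r^{-3/2}u\|_{L^2}\right)\quad\mbox{for }\|u\|_{H^1}\leq1,
\]
and differences are estimated in the same way. The contraction principle gives local existence and uniqueness, and the two estimates for $R=\infty$. By Hypothesis~1, the energy is comparable to $\|(u,u_t)\|^2_{H^1\times L^2}$ near $0$, which gives global existence and \eqref{eq:stab}. For $R<\infty$, cut off the data at time $t$ between $R+1$ and $R+2$ and use the finite speed of propagation.
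\end{proof}

\section{Estimate of the energy at large scales}\label{S:2}

We begin by bounding a weighted energy by the local energy, in $L^{2p}$ in time. The attractive tail of $V$ is essential here.

\begin{proposition}\label{PR:1}
For $\delta$ small and any $T\geq2$, we have $\|\zeta\|_{L^{2p}}^p\lesssim\cM$.
\end{proposition}

\begin{proof}
Let $F_r$ be the derivative of $F$ in $r$ at fixed $u$. In the sense of distributions on $r>0$, the density $e$ of \eqref{def:e} satisfies $e_t=(u_tu_r)_r$, and
\begin{align*}
(u_tu_r)_t&=\left(\tfrac12\left(u_t^2+u_r^2-(1+V)u^2\right)+F\right)_r+\tfrac12V'u^2-F_r,\\
(u^2)_{tt}&=(u^2)_{rr}+2\left(u_t^2-u_r^2-(1+V)u^2+uN\right).
\end{align*}
For $R\in\{2,4,8,\dots\}$, let $\psi_R=\psi\exp(-r/R)$, where $\psi$ is smooth, nondecreasing, equal to $0$ for $r\leq R_0$ and to $1$ for $r\geq R_0+1$. Let $\nu=\epsilon R^{-4}$, with $\epsilon\in(0,1)$ to be chosen, and define
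\[
\cI_R=\int\psi_R\left(e+\Big(\nu-\frac1{4R^2}\Big)u^2\right).
\]
For $\delta$ small, $\frac18\int\psi_R\ee\leq\cI_R\leq\int\psi_R\ee$. Up to errors $O(z^2)$, we may replace $\psi_R'$ by $-\psi_R/R$ and $\psi_R''$ by $\psi_R/R^2$. Hence, on $[0,T]$,
\begin{align*}
\ddot\cI_R&=\frac1{R^2}\int\psi_R\Big(u_r^2-\frac{u^2}{4R^2}\Big)+\frac1R\int\psi_R\Big(\frac12V'u^2-F_r\Big)+\frac1{R^2}\int\psi_R\Big(F-\frac12uN\Big)\\
&\quad+2\nu\int\psi_R\left(u_t^2-u_r^2+O(u^2)\right)+O(z^2).
\end{align*}
The first integral equals $\int\psi_R(u_r-\frac u{2R})^2+O(z^2)$. For a lower bound, we may thus replace its coefficient $R^{-2}$ by the smaller number $4\nu$. On $r\geq R_0$, we have $|F|+|uN|\lesssim\delta r^{-2}u^2$ and $|F_r|\lesssim\delta r^{-3}u^2$. Therefore,
\[
\ddot\cI_R\geq2\nu\int\psi_R\ee+\int\psi_Ru^2\left(\frac{c_0}{4Rr^3}-\frac{C_1\delta}{R^2r^2}-C_1\nu\right)-C_1z^2,
\]
with $C_1$ independent of $\epsilon$.

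Given a large $K$, take $\epsilon=c_0/(8C_1K^3)$ and then $\delta$ small depending on $K$. The last bracket is nonnegative for $r\leq KR$. For $r\geq KR$, it is at least $-2C_1\nu$, and there $\psi_R\leq e^{-K/2}\psi_{2R}$. We fix $K$ such that $16C_1e^{-K/2}\leq\frac1{32}$ and obtain
\[
-\ddot\cI_R+\nu\cI_R\leq\frac\nu{32}\cI_{2R}+C_1z^2=:\Xi\quad\mbox{on }[0,T].
\]
By the maximum principle and \eqref{eq:stab},
\[
\cI_R(t)\leq C\delta^2\left(e^{-\sqrt\nu t}+e^{-\sqrt\nu(T-t)}\right)+\frac1{2\sqrt\nu}\int_0^Te^{-\sqrt\nu|t-s|}\,\Xi(s)\ud s.
\]
Young's inequality now gives
\[
\|\cI_R\|_{L^p(0,T)}\leq\frac1{32}\|\cI_{2R}\|_{L^p(0,T)}+CR^4\cM^{2/p}.
\]
The number $\sup_RR^{-4}\|\cI_R\|_{L^p(0,T)}$ is finite by \eqref{eq:stab}, so it is at most $2C\cM^{2/p}$. We conclude using $\zeta^2\lesssim z^2+\sum_RR^{-6}\cI_R$.
\end{proof}

From now on, $U=\theta u$, where $\theta(t)\in[0,1]$ is smooth, supported in $[0,T]$ and equal to $1$ on $[1,T-1]$, with derivatives bounded independently of $T$. Then
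\begin{equation}\label{eq:U}
U_{tt}+LU=N(U)+B,\qquad \|B\|_{1,0}+\|B\|_{2,0}\lesssim\delta.
\end{equation}
Indeed, $B=2\theta'u_t+\theta''u+\theta N(u)-N(U)$ is supported in two time intervals of length one. We have $|U|\lesssim\min(\delta,\rho^3\zeta)$. Using Lemma~\ref{LE:1} for $r\leq2$ and Proposition~\ref{PR:1} for $r\geq2$, we get
\begin{equation}\label{eq:Nloc}
\|N(U)\|_{L^2(\R\times(0,R_0+2))}\lesssim\cM.
\end{equation}

\section{Estimate of the radiation component}\label{S:3}

We turn to the time frequencies above the threshold. The next proposition splits this part of the solution into a function which varies slowly in $r$ and a remainder which is small at large distances.

Let $(\tau,\xi)$ be the Fourier variables of $(t,r)\in\R^2$. For $\eta>0$, let $S_\eta$ be the multiplier with symbol $\chi(\xi/\eta)$, and let $\Pi_\eta$ be the one with symbol $\chi\big((\tau^2-1)_+/(20\eta)^2\big)$. We set $Q_\eta=1-S_\eta$ and $P_\eta=1-\Pi_\eta$.

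\begin{proposition}\label{PR:2}
Let $\delta$ be small and $T\geq2$. For any $\eta\in(0,\frac1{250}]$, one can write $P_\eta U=\sigma+y$, where $\sigma$ is defined on $\R^2$, has its spectrum in $|\xi|\leq4\eta$, and
\begin{align}
&\|(\sigma,\sigma_t,\sigma_r)\|_{2,-9}\leq C_\eta\cM,\label{eq:sigma}\\
&\|(y,y_t,y_r)(\cdot,r)\|_{L^2(\R)}\leq C_\eta\big(\delta+r^{-1/2}\cM\big)\quad\mbox{for }r\geq R_0.\label{eq:y}
\end{align}
Moreover,
\begin{equation}\label{eq:PU}
\|(P_\eta U,\partial_tP_\eta U,\partial_rP_\eta U)\|_{2,-9}\leq C_\eta\cM.
\end{equation}
\end{proposition}

\begin{proof}
In this proof, $f\preceq g$ means $f\leq C\eta^{-C}g$ with $C$ independent of $\eta$.

\smallskip
\emph{Step 1. A parametrix.}
Call a multiplier in one or both variables \emph{admissible} if each derivative of its symbol, including that of order zero, has $L^2$ norm $\preceq1$. Each absolute moment of its kernel is then $\preceq1$. Thus it is bounded for the norms $\|\cdot\|_{q,s}$ and preserves pointwise bounds by powers of $\rho$ or $\langle r\rangle$, with constants $\preceq1$. The operators $S_\eta$ and $\Pi_\eta$ are admissible, and $Q_\eta$ is the product of $\partial_r^{20}$ and an admissible multiplier. In particular,
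\begin{equation}\label{eq:symb}
|f|\lesssim1,\quad|f^{(20)}|\lesssim\langle r\rangle^{-20}\quad\Longrightarrow\quad|Q_\eta f|\preceq\langle r\rangle^{-20}.
\end{equation}

Let $\widetilde V$ and $\tilde b$ be smooth on $\R$, zero for $r\leq\frac12$, and equal to $V$ and $b/r^2$ for $r\geq1$. Fix an integer $J\geq20/\alpha$ and set $V_\eta=S_{\eta/J}\widetilde V$. Then
\[
|V_\eta|\preceq\rho^{-\alpha},\qquad|\widetilde V-V_\eta|\preceq\rho^{-20}.
\]
Multiplying $J$ times by $V_\eta$ moves the frequency $\xi$ by at most $2\eta$ and does not change $\tau$.

The symbol $\xi^2+1-\tau^2$ of $D=\partial_t^2-\partial_r^2+1$ does not vanish on the two sets
\[
\{\tau^2-1\geq(20\eta)^2,\ |\xi|\leq14\eta\},\qquad\{\tau^2-1\leq(30\eta)^2,\ |\xi|\geq38\eta\}.
\]
Multiplying its inverse by a smooth cutoff, we obtain a multiplier $G$ which inverts $D$ on these sets, and such that $G$, $\partial_tG$ and $\partial_rG$ are admissible. Let $\cR=\sum_{j<J}(-GV_\eta)^jG$. Summing telescoping series, we find
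\begin{align}
(D+V_\eta)\cR P_\eta S_\eta&=P_\eta S_\eta-(-V_\eta G)^JP_\eta S_\eta,\label{eq:right}\\
M&=M\cR(D+V_\eta)+M(-GV_\eta)^J,\label{eq:left}
\end{align}
where $M$ is either $Q_{40\eta}\Pi_\eta$ or $S_{6\eta}P_\eta$. Both remainders gain the weight $\rho^{-20}$.

Let $\mu=(1-\chi)\mathbf 1_{r>0}$ and $X=\mu U$, considered on $\R^2$. By \eqref{eq:U},
\begin{equation}\label{eq:X}
(D+\widetilde V)X=\cC+\cD+\mu B+\cK,
\end{equation}
where $\cC=\tilde bX^3$, $\cD=\mu N(U)-\cC$ and $\cK=-2\mu'U_r-\mu''U$. We have $|X|^3\lesssim(\rho^3\zeta)^{p-1}|X|$, and $a$ decays rapidly. Proposition~\ref{PR:1} thus gives
\[
\|X^3\|_{2,-9}+\|\cD\|_{2,1}\lesssim\cM,\qquad\|X\|_{2p,-3}+\|\cK\|_{2p,10}\lesssim\cM^{1/p}.
\]
The quantity to be estimated is
\[
\cY(\eta)=\cM+\|Q_\eta\cC\|_{2,1}.
\]
From \eqref{eq:stab}, we know a priori that $\cY(\eta)\preceq\cM+\sqrt T$.

\smallskip
\emph{Step 2. Propagation from infinity.}
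Define $\sigma=\cR P_\eta S_\eta\cC$ and $y=P_\eta U-\sigma$. The function $\sigma$ has the announced spectrum and satisfies \eqref{eq:sigma} with $C_\eta\preceq1$. By \eqref{eq:stab}, we also have $y\in H^1(\R\times(0,\infty))$ and $\|y_r\|_{\infty,0}\preceq\delta$. For $r\geq2$, \eqref{eq:right} and \eqref{eq:X} give $y_{tt}+Ly=f+P_\eta B$, where
\[
f=P_\eta(Q_\eta\cC+\cD)+(-V_\eta G)^JP_\eta S_\eta\cC-(\widetilde V-V_\eta)\sigma,\qquad\|f\|_{2,1}\preceq\cY(\eta).
\]
We use $r$ as the evolution variable, as in Kato's growth estimates \cite{Ka}. For $r\geq R_0$, let
\[
\cT(r)=\int_\R\left(y_t^2+y_r^2-(1+V)y^2\right)\ud t.
\]
The spectrum of $y$ lies in $\tau^2\geq1+\eta^2$, so that
\[
\cT\geq\int\left(y_r^2+(\eta^2-V)y^2\right)\ud t\quad\mbox{and}\quad\int\left(y^2+y_t^2+y_r^2\right)\ud t\preceq\cT.
\]
After a regularization in $t$, the equation gives
\[
\cT'=-V'\int y^2\ud t-2\int y_r(f+P_\eta B)\ud t.
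\]
Consequently,
\[
\left(\frac{\cT}{\eta^2-V}\right)'\geq-\frac2{\eta^2}\int|y_r|\,|f+P_\eta B|\ud t.
\]
Since $\cT$ is integrable, it tends to $0$ along a sequence $r\to\infty$. Integrating from infinity, we get for $R\geq R_0$
\[
\sup_{r\geq R}\cT\preceq\int_R^\infty\!\!\int|y_r|\,|f+P_\eta B|\preceq\Big(\sup_{r\geq R}\cT\Big)^{1/2}R^{-1/2}\|f\|_{2,1}+\delta^2,
\]
where the middle term is finite. Hence
\begin{equation}\label{eq:y0}
\|(y,y_t,y_r)(\cdot,r)\|_{L^2}\preceq\delta+r^{-1/2}\cY(\eta)\quad\mbox{for }r\geq R_0.
\end{equation}

\smallskip
\emph{Step 3. High spatial frequencies.}
We claim that
\begin{equation}\label{eq:split}
Q_{40\eta}X=X_1+X_2,\qquad\|X_1\|_{2,-3/4}\preceq\cY(\eta),\qquad\|X_2\|_{2p,10}\preceq\cM^{1/p}.
\end{equation}
Since $Q_{40\eta}\sigma=0$, we have
\[
Q_{40\eta}P_\eta X=Q_{40\eta}\left(\mathbf 1_{r\geq R_0}y-\mathbf 1_{r<R_0}\sigma\right)+Q_{40\eta}\left(\mathbf 1_{r<R_0}P_\eta X\right).
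\]
The first term is of type $X_1$ by \eqref{eq:y0} and \eqref{eq:sigma}, and the second is of type $X_2$.

For $M=Q_{40\eta}\Pi_\eta$, we have $M\cR S_\eta=0$. Thus \eqref{eq:left} and \eqref{eq:X} give
\[
MX=M\cR\left(Q_\eta\cC+\cD+\mu B\right)+M\cR\big(\cK-(\widetilde V-V_\eta)X\big)+M(-GV_\eta)^JX.
\]
The first term is of type $X_1$ and the other two are of type $X_2$. This proves \eqref{eq:split}.

\smallskip
\emph{Step 4. Iteration in $\eta$.}
Let $X_0=S_{40\eta}X$. Then
\[
|X|+|X_0|\preceq\min(\delta,\rho^3\zeta),\qquad\|X_0^3\|_{2,-9}\preceq\cM.
\]
The function $(S_\eta\tilde b)X_0^3$ has its spectrum in $|\xi|\leq242\eta$, and so it is annihilated by $Q_{250\eta}$. By \eqref{eq:symb}, $\|(Q_\eta\tilde b)X_0^3\|_{2,1}\preceq\cM$. Therefore,
\[
\cY(250\eta)\preceq\cM+\|X^3-X_0^3\|_{2,-1}.
\]
Let $R\geq1$. The region $\rho\leq R$ contributes $\preceq R^8\cM$ to the last norm. In the region $\rho>R$, we use
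\[
|X^3-X_0^3|\lesssim(|X|+|X_0|)^2|X_1+X_2|\preceq|X_1|+(\rho^3\zeta)^{p-1}|X_2|,
\]
together with \eqref{eq:split} and H\"older's inequality in time. We obtain
\[
\cY(250\eta)\leq C\eta^{-C}\left(R^8\cM+R^{-1/4}\cY(\eta)\right).
\]
Choosing $R^{1/4}=C\eta^{-C-1}$, this becomes
\[
\cY(250\eta)\leq C'\eta^{-C'}\cM+\eta\,\cY(\eta).
\]
We iterate along $\eta_j=250^{-j}\eta$:
\[
\cY(\eta)\leq C'\cM\sum_{j=1}^n\eta_1\cdots\eta_{j-1}\eta_j^{-C'}+\eta_1\cdots\eta_n\,\cY(\eta_n).
\]
The products $\eta_1\cdots\eta_n$ decay faster than any exponential. So the series converges, and the last term tends to $0$ by the a priori bound. Hence $\cY(\eta)\leq C_\eta\cM$, and \eqref{eq:y} follows from \eqref{eq:y0}.

\smallskip
\emph{Step 5. The region $r\leq R_0$.}
Only this part of \eqref{eq:PU} remains. Let $h$ be the time Fourier transform of $P_\eta U$ at a frequency $|\tau|\geq1$, and let $g=(L-\tau^2)h$. By Plancherel's theorem, \eqref{eq:U} and \eqref{eq:Nloc}, it suffices to prove, uniformly for almost every $\tau$, that
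\[
\int_0^{R_0}\left(|h'|^2+\tau^2|h|^2\right)\lesssim\int_{R_0}^{R_0+1}\left(|h'|^2+\tau^2|h|^2\right)+\int_0^{R_0+1}|g|^2.
\]
For any fixed $r_0>0$, Gronwall's lemma bounds $|h'|^2+\tau^2|h|^2$ on $[r_0,R_0]$ by the right-hand side. On $(0,r_0)$, the equation and \eqref{on:0} give
\[
\left[(r_0+r)\Big(|h'|^2+\tau^2|h|^2-\frac{2\ell}{r^2}|h|^2\Big)\right]'\geq|h'|^2+\tau^2|h|^2-Cr_0\Big(|g|+\frac{|h|}r\Big)|h'|.
\]
Since $\ell r^{-3/2}h\in L^2$, the term $\ell|h|^2/r^2$ tends to $0$ along a sequence $r\to0$. We integrate over $(0,r_0)$ and, for $r_0$ small, absorb the last term using Hardy's inequality.
\end{proof}

As a consequence, the derivatives can be removed from the local norm. Let
\[
z_0(t)=\|U(t)\|_{L^2(0,R_0+2)}.
\]

\begin{lemma}\label{LE:2}
We have $\|z\|_{L^{2p}}\lesssim\|z_0\|_{L^{2p}}+\delta^{1-1/p}\cM^{1/p}$.
\end{lemma}

\begin{proof}
Take $\eta=\frac1{250}$. The times where $\theta\neq1$ contribute $O(\delta)$. The local energy norm of $P_\eta U$ is $O(\cM)$ in $L^2_t$ by \eqref{eq:PU}, and $O(\delta)$ in $L^\infty_t$. It is therefore $O(\delta^{1-1/p}\cM^{1/p})$ in $L_t^{2p}$.

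The function $h=\Pi_\eta U$ solves $Lh=-h_{tt}+\Pi_\eta(N(U)+B)$. We multiply by $h$ times the square of a cutoff and use $V\geq-C/r$ to get
\[
\|h\|_{H^1(0,R_0+1)}\lesssim\big\|\big(h,h_{tt},\Pi_\eta(N(U)+B)\big)\big\|_{L^2(0,R_0+2)}.
\]
The functions $h$, $h_t$, $h_{tt}$ are time convolutions of $U$ with Schwartz functions, so they contribute $O(\|z_0\|_{L^{2p}})$. The last term is $O(\cM)$ in $L^2_t$ by \eqref{eq:U} and \eqref{eq:Nloc}, and $O(\delta)$ in $L^\infty_t$ by Lemma~\ref{LE:1}. We interpolate again.
\end{proof}

\section{Estimate of the resonant interaction}\label{S:4}

We now bound the part of the nonlinearity which emits radiation. This is the counterpart of \cite[Proposition~2]{KM}, where a single generalized eigenfunction suffices.

By Hypothesis~1, $p\Sigma$ is a compact subset of $(1,\infty)$. Fix $\lambda\in C_c^\infty(1,\infty)$ equal to $1$ on $p\Sigma$. A hat denotes the Fourier transform in time. Define $\cJ_A(t)$ by
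\[
\widehat{\cJ_A}(\tau)=\lambda(\tau)\int_0^\infty\widehat{N(U)}(\tau,r)\,Y_\tau(r)\chi_A(r)\ud r.
\]

\begin{proposition}\label{PR:3}
For $\delta$ small, any $T\geq2$ and any $A\geq R_0$,
\[
\|\cJ_A\|_{L^2(\R)}\lesssim\sqrt A\,\delta+\frac{\cM}{\sqrt A}.
\]
\end{proposition}

\begin{proof}
Fix $\eta$ so small that the symbol of $P_\eta$ equals $1$ on the support of $\lambda$, and let $\tau$ belong to this support. The functions $Y_\tau$ are uniformly bounded, because $(Y_\tau')^2+(\tau^2-1-V)Y_\tau^2$ is nonincreasing on $[R_0,\infty)$. Pairing the Fourier transform of \eqref{eq:U} with $Y_\tau\chi_A\in H_0^1$, we find
\[
\int\widehat{N(U)}\,Y_\tau\chi_A=-\int\widehat B\,Y_\tau\chi_A+\int\left(2\chi_A'\hat y_r+\chi_A''\hat y\right)Y_\tau+\int f_AY_\tau,
\]
where $f_A=2\chi_A'\hat\sigma_r+\chi_A''\hat\sigma$. Here $\chi_A'$ and $\chi_A''$ are restricted to $r>0$, so they are supported in $[A,2A]$. In $L^2_\tau$, the first term is $O(\sqrt A\,\delta)$ by \eqref{eq:U}, and the second is $O(\delta+A^{-1/2}\cM)$ by \eqref{eq:y}.

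In the third term, $\sigma$ may be large, but it oscillates more slowly than $Y_\tau$. We write
\[
\int f_AY_\t=\int f_A\,S_{6\eta}(\mu Y_\tau)+\int(Q_{6\eta}f_A)\,\mu Y_\tau.
\]
Since $(D+V_\eta)(e^{i\tau t}\mu Y_\tau)=O(\rho^{-20})$, the identity \eqref{eq:left} with $M=S_{6\eta}P_\eta$ gives $|S_{6\eta}(\mu Y_\tau)|\lesssim\rho^{-20}$. Next, $\hat\sigma$ has its spectrum in $|\xi|\leq4\eta$. Thus $Q_{6\eta}f_A$ does not change when $\chi_A'$ and $\chi_A''$ are replaced by $Q_\eta\chi_A'$ and $Q_\eta\chi_A''$. By \eqref{eq:symb}, these two functions are $O(A^{-1}\langle r\rangle^{-20})$. It follows that
\[
\Big|\int f_AY_\tau\Big|\lesssim A^{-1}\big\|\rho^{-9}(\hat\sigma,\hat\sigma_r)(\tau,\cdot)\big\|_{L^2},
\]
and \eqref{eq:sigma} completes the proof.
\end{proof}

\section{Conclusion of the proof of Theorem~\ref{TH:1}}\label{S:5}

We claim that $\cM\lesssim\delta$ for $\delta$ small, uniformly in $T$. If not, there are solutions $u_n$ and times $T_n$ such that $\delta_n\to0$ and $\cM_n/\delta_n\to\infty$. By Lemma~\ref{LE:2},
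\[
\cM_n^2\lesssim\int z_{0,n}^{2p}\ud t.
\]

\emph{Choice of a time.}
Let $\eta_j=250^{-j}$ for $j\geq1$, and set
\[
\Lambda_n(t)=\zeta_n^{2p}+\|B_n\|_{L^2}^2+\sum_{j\geq1}c_j\|\rho^{-9}P_{\eta_j}U_n\|_{L^2}^2+\sum_A\sqrt A\,|\cJ_{A,n}|^2.
\]
The last sum runs over the dyadic $A\in[R_0,\cM_n/\delta_n]$. By Propositions~\ref{PR:1}, \ref{PR:2} and~\ref{PR:3}, one can choose $c_j>0$ independent of $n$ such that $\int\Lambda_n\lesssim\cM_n^2$. Let $\mathrm{d}m=(1+t^2)^{-1}\mathrm{d}t$. By Fubini's theorem, there are times $t_n$ such that
\begin{equation}\label{eq:good}
\varepsilon_n:=z_{0,n}(t_n)>0,\qquad\int\Lambda_n(t_n+t)\ud m(t)\lesssim\varepsilon_n^{2p}.
\end{equation}
Note that $\varepsilon_n\lesssim\delta_n\to0$.

\smallskip
\emph{The limit solution.}
Let $v_n(t)=U_n(t_n+t)/\varepsilon_n$ and $\cH=\langle r\rangle^3H_0^1$. By \eqref{eq:good}, $v_n$ is bounded in $L^{2p}(\mathrm{d}m,\cH)$ and in $H^1$ of bounded subsets of $\R\times(0,\infty)$. Along a subsequence, $v_n\to v$ weakly and almost everywhere. By compactness of the trace, $\|v(0)\|_{L^2(0,R_0+2)}=1$, so $v\neq0$. From \eqref{eq:U} and \eqref{eq:good}, since $p\geq2$,
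\[
v_{tt}+Lv=0,\qquad P_{\eta_j}v=0\quad\mbox{for all }j.
\]
Thus the $\cH$-valued tempered distribution $\hat v$ is supported in $[-1,1]$, and $(L-\tau^2)\hat v=0$.

If $\tau^2$ is not in the spectrum of $L$, then $L-\tau^2$ is an isomorphism from $\cH$ to $\langle r\rangle^3H^{-1}$. Indeed, conjugation by $\langle\epsilon r\rangle^3$ changes it by $O(\epsilon)$ as an operator from $H_0^1$ to $H^{-1}$. Hence $\hat v$ is supported in $\Sigma\cup(-\Sigma)$.

Let $\omega$ be the smallest positive point of this support. It is \emph{isolated} in the support. This is clear if $\omega<1$, and if $\omega=1$ the support is $\{-1,1\}$. The corresponding component of $v$ is therefore $e^{i\omega t}$ times a polynomial in $t$. Being a convolution of $v$ with a Schwartz function, it belongs to $L^{2p}(\mathrm{d}m,\cH)$, so the polynomial is constant. By the equation, this component is $\beta e^{i\omega t}Y_\omega$ with $\beta\neq0$.

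The spectrum of $v^p$ consists of sums of $p$ points of the support of $\hat v$. A sum containing a negative point is at most $p-1-\omega$, which is less than $p\omega$ because $\omega>\frac12$ and $p\leq3$. A sum of positive points, not all equal to $\omega$, exceeds $p\omega$ by a fixed amount. So there is a Schwartz function $\varphi(t)$ such that
\begin{equation}\label{eq:extract}
\varphi*v^p=\beta^pe^{ip\omega t}Y_\omega^p.
\end{equation}

\smallskip
\emph{The contradiction.}
Fix a dyadic $A\geq R_0$. We have $\cJ_A=\int K_A(\cdot,r)*N(U)(\cdot,r)\ud r$, where $\widehat{K_A}=\lambda Y_\tau\chi_A$. In particular,
\[
|K_A|\leq C_A\,r\,\langle t\rangle^{-4}\mathbf 1_{r\leq2A}.
\]
On $r\leq2A$, we have $r|N(U)|\leq C_A\zeta^p$. Thus the functions $\varepsilon_n^{-p}rN(U_n)(t_n+\cdot)$ are bounded in $L^2(\mathrm{d}m\ud r)$ on this region. They converge almost everywhere, hence weakly, to $ra_pv^p$. It follows that, for every $t$,
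\[
\varepsilon_n^{-p}\cJ_{A,n}(t_n+t)\to\cJ_A^\infty(t):=\int\big(K_A*a_pv^p\big)(t,r)\ud r.
\]
By \eqref{eq:good} and Fatou's lemma, $\int|\cJ_A^\infty|^2\ud m\lesssim A^{-1/2}$. On the other hand, \eqref{eq:extract} gives $(\varphi*\cJ_A^\infty)(0)=\beta^p\Gamma_A(\omega)$. Therefore,
\[
|\beta|^p\,|\Gamma_A(\omega)|\lesssim A^{-1/4}.
\]
Letting $A\to\infty$ contradicts Hypothesis~2, and the claim is proved.

\smallskip
Proposition~\ref{PR:1} now gives $\int_0^T\zeta^{2p}\lesssim\delta^2$ for all $T$. Reversing time, we obtain \eqref{eq:main}. Finally, by Lemma~\ref{LE:1} and \eqref{eq:main},
\[
E_R(t)^p\lesssim\int_{t-1}^{t+1}E_{R+2}(s)^p\ud s\to0\quad\mbox{as }t\to\pm\infty.
\]
The proof of Theorem~\ref{TH:1} is complete.

\section{Proof of Corollary~\ref{CO:1}}\label{S:6}

The function $u=r\phi$ solves \eqref{eq:u} with $V=-2Z/r$, $a=0$, $\ell=0$ and $p=3$. Hypothesis~1 is equivalent to $Z<\frac{\sqrt3}2$. The points of $\Sigma$ are $\omega=\sqrt{1-\kappa^2}$, where $\kappa=Z/n$ and $n\in\{1,2,\dots,\infty\}$. Recall that
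\[
Y_\omega=re^{-\kappa r}\sum_{j\geq0}(-1)^jm_jr^j,\qquad m_j=\frac{(2Z)^j}{j!\,(j+1)!}\prod_{i=1}^j\Big(1-\frac in\Big).
\]
Write the cube of the series as $\sum(-1)^jb_jr^j$. Then $b_0=1$, $b_1=3(Z-\kappa)$ and $|b_j|\leq(18|Z|)^j/j!^2$.

Let $k^2=9\omega^2-1=8-9\kappa^2$. The Laplace transform $\cG$ of $Y_{3\omega}$ satisfies $((s^2+k^2)\cG)'=2Z\cG$ and $s^2\cG\to1$ as $s\to\infty$. Hence
\[
\cG(s)=\frac1{s^2+k^2}\exp\left(\frac{2Z}k\Big(\arctan\frac sk-\frac\pi2\Big)\right).
\]
This function is positive and analytic on $\R$. Writing $\cG(3\kappa+s)=\cG(3\kappa)\sum\gamma_js^j$, we find
\[
\gamma_{-1}=0,\qquad\gamma_0=1,\qquad8\gamma_{j+1}=\Big(\frac{2Z}{j+1}-6\kappa\Big)\gamma_j-\gamma_{j-1}.
\]
Termwise integration gives
\[
\int_0^\infty r^{-2}Y_\omega^3Y_{3\omega}\ud r=\cG(3\kappa)\,\Theta_n(Z),\qquad\Theta_n(Z)=-\sum_{j\geq0}(j+1)!\,b_j\gamma_{j+1}.
\]
For $n=\infty$, one first inserts a factor $e^{-sr}$ and then lets $s\to0$. This is allowed because $Y_1$ is a multiple of $\sqrt rJ_1(\sqrt{8Zr})=O(r^{1/4})$, so that the integral converges absolutely.

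The $b_j$ and $\gamma_j$ are polynomials in $Z$. For complex $|Z|\leq1$, the recursion gives $|\gamma_j|\leq1$. So the functions $\Theta_n$ are holomorphic in the unit disc and bounded uniformly in $n$. Since $\gamma_1=\frac14(Z-3\kappa)$ and $\gamma_2=-\frac18+O(Z^2)$, we have, uniformly in $n$,
\[
\Theta_n(Z)=-\gamma_1-2b_1\gamma_2+O(Z^2)=\frac Z2+O(Z^2).
\]
Let $\mathcal Z$ be the set of all zeros of the functions $\Theta_n$ in $(0,\frac{\sqrt3}2)$. It is at most countable and bounded away from $0$. For $Z\notin\mathcal Z$, Hypothesis~2 holds and Theorem~\ref{TH:1} applies.

Finally, $\sup_ru^2/r\leq E_R+C\delta^2/R$ for every $R$, so this supremum tends to $0$. By Hardy's inequality, $\|\phi\|_{L^6}^6\lesssim\delta^2(\sup_ru^2/r)^2\to0$. We conclude by interpolation with $L^2$.

\section{Proof of Corollary~\ref{CO:2}}\label{S:7}

We first estimate the monopole, and then show that the golden rule integral has the same sign for all $\omega\in\Sigma$. The decimal constants below come from values of elementary functions and from the tabulated first zeros of Bessel functions.

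\subsection{The profile}
The static equation reads $W''=(1-q)W$, with $q=(1-W^2)/r^2$. For $W=e^{-r}\upsilon$, it becomes $\upsilon''-2\upsilon'+q\upsilon=0$. Set
\[
\underline W=\frac32e^{-r}-\frac12e^{-2r}\ \leq\ \overline W=\frac{2+3r}{2+r}e^{-r}.
\]
The function $\underline W$ is a subsolution. Indeed, with $E=e^{-r}$, we have $1-\underline W=(1-E)(1-\frac E2)$ and $r^2E\leq(1-E)^2$. Thus
\[
q\upsilon\geq\frac32E\,\frac{(1-\frac E2)(1-\frac E3)}{1-E}\geq\frac32E=2\upsilon'-\upsilon''.
\]
The function $\overline W$ is a supersolution, which means that
\[
q\leq\frac{8(3+r)}{(2+r)^2(2+3r)}.
\]
For $r\geq2$, this follows from $q\leq r^{-2}$. For $r\leq2$, the inequality $e^{-r}\geq\frac{2-r}{2+r}$ gives $\overline W\geq1-\frac{4r^2}{(2+r)^2}$, and the claim reduces to $4(r-1)^2(r+1)+r^2\geq0$.

Hence there is a solution with $\underline W\leq W\leq\overline W$. It is the only positive solution with $W(0)=1$ and $W(\infty)=0$. Indeed, on an interval where $W_1>W_2$, the Wronskian $W_1'W_2-W_1W_2'$ increases, which is incompatible with $W_1-W_2$ vanishing at both ends. The bounds on $W$ and its equation give \eqref{on:0} with $\ell=1$, and \eqref{on:infty} with $\alpha=2$.

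We have $W'\leq0$. Otherwise, take a maximal interval on which $W'>0$. At its left end, $W''\geq0$, that is, $r^2+W^2\geq1$. This inequality persists on the interval, so $W'$ would never return to $0$. Moreover,
\begin{equation}\label{eq:decay}
-\frac{W'}W\geq\frac{2r^2}{2r^2+1}\quad\mbox{for }r\geq1.
\end{equation}
To see this, let $W_0>0$ satisfy \eqref{eq:decay} with equality. For $r\geq1$,
\[
\frac{W_0''}{W_0}=1-\Big(\frac{2r+1}{2r^2+1}\Big)^2\leq1-\frac1{r^2}\leq\frac{W''}W.
\]
So $W'W_0-WW_0'$ is nondecreasing, and it tends to $0$.

Next, we claim that
\begin{equation}\label{eq:V}
-\min\Big(\frac12,\frac1{2r},\frac1{r^2}\Big)\leq V\leq\frac2{r^2}.
\end{equation}
The bounds involving $r^{-2}$ are clear. For $r\leq0.78$, we have $3\underline W^2\geq1$. For $r\geq0.78$, the function $3\underline W^2$ is convex, and its tangent at $r=\frac32$ gives $3\underline W^2\geq1.08-0.53r$. This is at least $1-\frac r2$ for $r\leq2$, whence $V\geq-\frac1{2r}$. On $[0.78,1]$, the bound $V\geq-\frac12$ follows from $3\underline W(1)^2>0.7$.

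Comparison with the hydrogen atom now gives $L\geq\frac{15}{16}$. Thus Hypothesis~1 holds.

\subsection{The Fermi golden rule}
Let $\omega\in\Sigma$, $Y=Y_\omega$ and $g=Y_{2\omega}$. Set
\[
\kappa^2=1-\omega^2\in[0,\tfrac1{16}],\qquad k^2=4\omega^2-1\in[\tfrac{11}4,3],\qquad h=\frac{WY}{r^2}.
\]
Since $p=2$, Hypothesis~2 follows if we prove that
\begin{equation}\label{eq:goal}
\int_0^\infty hYg\ud r>0.
\end{equation}
We show that the first positive arch of $g$ outweighs all its negative arches.

Let $r_1<r_2<\cdots$ be the positive zeros of $g$. By \eqref{eq:V} and Sturm comparison,
\[
\frac53<\frac\pi{\sqrt{3.5}}\leq r_1\leq\frac{4.5}k<2.72.
\]
The upper bound uses the function $\frac{\sin kr}{kr}-\cos kr$. Comparing $Y$ with $\sqrt rJ_1(\sqrt{2r})$, we get $Y>0$ on $(0,7]$ and $Y'>0$ on $(0,2.8]$.

\smallskip
\emph{Growth of $Y$.}
The function $\mathfrak m=rY'/Y$ solves
\[
r\mathfrak m'-\mathfrak m+\mathfrak m^2=-\Omega,\qquad\Omega=1-3W^2-\kappa^2r^2.
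\]
We claim that $\mathfrak m\leq1+\overline W$ on $(0,\frac53]$. By Sturm comparison, it suffices to check there that
\[
r\overline W'+(1-\overline W)(1+2\overline W)\geq\frac{r^2}{16}.
\]
The function $-\overline W'/\overline W=1-\frac4{(2+r)(2+3r)}$ is concave and vanishes at $0$. This has two consequences. First,
\[
-r\overline W'\leq2\overline W\log(1/\overline W)\leq1-\overline W^2.
\]
Second, $-\overline W'/r$ decreases, and hence so does $(1-\overline W)/r^2$. Since $0.36<\overline W(\frac53)<0.37$, the left-hand side is at least $\overline W(1-\overline W)\geq0.08\,r^2$, as required.

On $[\frac53,2.72]$, we have $\Omega>0$, so $\mathfrak m$ cannot cross the level $1.37$ upwards. Using also $\overline W(1)<\frac23$, we obtain
\begin{equation}\label{eq:m}
0<\mathfrak m\leq2\ \mbox{ on }(0,r_1],\qquad\mathfrak m\leq\tfrac53\ \mbox{ on }[1,r_1],\qquad\mathfrak m(r_1)\leq1.37.
\end{equation}
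Multiplying by positive constants, we assume from now on that $Y(r_1)=h(r_1)=1$ and $g'(r_1)=-1$.

\smallskip
\emph{The first arch.}
We have $-h'/h=-W'/W+(2-\mathfrak m)/r$. By \eqref{eq:decay} and \eqref{eq:m}, this is nonnegative on $(0,r_1]$ and at least $1$ on $[1,r_1]$. Thus $h(r_1-x)\geq\exp\min(x,\frac23)$.

For $0\leq x\leq\frac23$, we have $Y(r_1-x)\leq1$ and $g(r_1-x)\leq x$, since $g$ is concave on $[1,r_1]$. Moreover, $(Y'g-Yg')'=3\omega^2Yg$, which gives $\int_0^{r_1}Yg=(3\omega^2)^{-1}\geq\frac13$. Therefore,
\begin{equation}\label{eq:arch1}
\int_0^{r_1}hYg\geq\frac{e^{2/3}}3-\int_0^{2/3}\big(e^{2/3}-e^x\big)x\ud x=1-\frac29e^{2/3}>0.56.
\end{equation}

\smallskip
\emph{The second arch.}
Let $r=r_1+x$ with $x\geq0$. Then $V<0$ and, by \eqref{eq:decay},
\begin{equation}\label{eq:hY}
hY=\frac W{W(r_1)}\Big(\frac{r_1Y}r\Big)^2,\qquad\frac W{W(r_1)}\leq\exp\Big(-x+0.3\,\frac xr\Big).
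\end{equation}
On $[1,\infty)$, the function $W$ is convex, so $\Omega$ is concave. Hence there is $r_*\leq\infty$ such that $0<\Omega\leq1$ on $[r_1,r_*)$ and $\Omega\leq0$ beyond $r_*$. If $r_*<\infty$, then $\kappa>0$, and $Y^2$ is convex and tends to $0$ on $[r_*,\infty)$. In particular, $|Y|$ is nonincreasing there.

By Sturm comparison, $r_2\leq r_1+\pi/k<7$ and $|g|\leq\sin(kx)/k$ on $[r_1,r_2]$. On this interval, $Y$ is positive, and it is concave up to $r_*$. Thus $Y\leq1+1.37x/r_1$, that is, $r_1Y/r\leq1+0.37x/r$. Using $\frac xr\leq\frac{3x}{5+3x}\leq\frac19+\frac{4x}{15}$ in \eqref{eq:hY}, we get
\[
hY\leq\exp\Big(-x+1.04\,\frac xr\Big)\leq1.13\,e^{-0.7x}.
\]
It follows that
\begin{equation}\label{eq:arch2}
\int_{r_1}^{r_2}hY|g|\leq1.13\,\frac{1+e^{-0.7\pi/k}}{0.49+k^2}\leq1.13\,\frac{1.281}{3.24}<0.45.
\end{equation}

\smallskip
\emph{The remaining arches.}
The integrand is nonnegative on $[r_2,r_3]$. Since $V\geq-0.3$ for $r\geq r_1$, we have $r_3-r_1\geq2\pi/\sqrt{3.3}>3.45$.

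Let $f=r_1Y/r$, and let a dot denote $r\partial_r$. Then $\ddot f+\dot f+\Omega f=0$. The quantity $\mathcal L=(f+\dot f)^2+\dot f^2$ satisfies, on $[r_1,r_*)$,
\[
\dot{\mathcal L}=-2(\dot f+\Omega f)^2-2\Omega(1-\Omega)f^2\leq0.
\]
By \eqref{eq:m}, $\mathcal L(r_1)\leq1.37^2+0.37^2<2.02$. Wherever $f\dot f\geq0$, we have $f^2\leq\mathcal L$. Hence $f^2\leq2.02$ on $[r_1,\infty)$, and \eqref{eq:hY} gives $hY\leq2.73\,e^{-x}$.

Finally, $(g'^2+k^2g^2)'=2Vgg'$ and $\int_{r_1}^\infty|V|\leq0.6$. Thus $|g|\leq k^{-1}e^{0.3/k}<0.73$ on $[r_1,\infty)$, and
\begin{equation}\label{eq:arch3}
\int_{r_3}^\infty hY|g|\leq2.73\cdot0.73\,e^{-3.45}<0.07.
\end{equation}
The estimates \eqref{eq:arch1}, \eqref{eq:arch2} and \eqref{eq:arch3} prove \eqref{eq:goal}. So Hypothesis~2 holds, and Corollary~\ref{CO:2} follows from Theorem~\ref{TH:1}.

\begin{thebibliography}{99}

\bibitem{BT} F. A. Bais and W. Troost, Zero modes and bound states of the supersymmetric monopole, Nuclear Phys. B 178 (1981), 125--140.

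\bibitem{BC} D. Bambusi and S. Cuccagna, On dispersion of small energy solutions to the nonlinear Klein Gordon equation with a potential, Amer. J. Math. 133 (2011), 1421--1468.

\bibitem{BP} V. S. Buslaev and G. S. Perelman, On the stability of solitary waves for nonlinear Schr\"odinger equations, Amer. Math. Soc. Transl. Ser. 2, 164 (1995), 75--98.

\bibitem{CDKP} G. Chen, G. Y. Diebou, A. Kairzhan and F. Pusateri, Global dynamics for the 1d quartic Klein--Gordon equation with an internal mode, arXiv:2610.06456.

\bibitem{CLY} G. Chen, Y. Li and Z. Yang, Asymptotic stability of moving kinks with an internal mode, arXiv:2611.13279.

\bibitem{CM} S. Cuccagna and M. Maeda, Asymptotic stability of kink with internal modes under odd perturbation, arXiv:2203.13468.

\bibitem{FV} P. Forg\'acs and M. S. Volkov, Resonant excitations of the 't Hooft--Polyakov monopole, Phys. Rev. Lett. 92 (2004), 151802.

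\bibitem{tH} G. 't Hooft, Magnetic monopoles in unified gauge theories, Nuclear Phys. B 79 (1974), 276--284.

\bibitem{Ka} T. Kato, Growth properties of solutions of the reduced wave equation with a variable coefficient, Comm. Pure Appl. Math. 12 (1959), 403--425.

\bibitem{KZ} T. W. Kirkman and C. K. Zachos, Asymptotic analysis of the monopole structure, Phys. Rev. D 24 (1981), 999--1004.

\bibitem{KK} A. I. Komech and A. A. Komech, Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field, Arch. Ration. Mech. Anal. 185 (2007), 105--142.

\bibitem{KM} M. Kowalczyk and Y. Martel, Kink dynamics under odd perturbations for (1+1)-scalar field models with one internal mode, arXiv:2203.04143.

\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space, J. Amer. Math. Soc. 30 (2017), 769--798.

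\bibitem{LP} T. L\'eger and F. Pusateri, Internal modes and radiation damping for quadratic Klein--Gordon in 3D, arXiv:2112.13163.

\bibitem{LLY} Z. Lei, J. Liu and Z. Yang, Energy transfer and radiation in Hamiltonian nonlinear Klein--Gordon equations: general case, preprint, 2023.

\bibitem{LPPSS} J. L\"uhrmann, J. M. Palacios, F. Pusateri, W. Schlag and S. Shahshahani, Asymptotic stability of the degree-one vortex in the abelian Yang--Mills--Higgs model, arXiv:2608.10610.

\bibitem{MM} Y. Martel and F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, Arch. Ration. Mech. Anal. 157 (2001), 219--254.

\bibitem{Mo} C. S. Morawetz, Time decay for the nonlinear Klein--Gordon equation, Proc. Roy. Soc. London Ser. A 306 (1968), 291--296.

\bibitem{PP} J. M. Palacios and F. Pusateri, Linearized dynamic stability for vortices of Ginzburg--Landau evolutions, preprint, 2024.

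\bibitem{Po} A. M. Polyakov, Particle spectrum in quantum field theory, JETP Lett. 20 (1974), 194--195.

\bibitem{RS} K. M. Russell and B. J. Schroers, On resonances and bound states of the 't Hooft--Polyakov monopole, arXiv:1012.3438.

\bibitem{Si} I. M. Sigal, Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions, Comm. Math. Phys. 153 (1993), 297--320.

\bibitem{SW} A. Soffer and M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, Invent. Math. 136 (1999), 9--74.

\end{thebibliography}

\end{document}
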